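\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}\newcommand\Z{\mathbb Z}\newcommand\T{\mathbb T}
\newcommand\cL{\mathcal L}\newcommand\cV{\mathcal V}\newcommand\cR{\mathcal R}
\newcommand\cP{\mathcal P}\newcommand\cK{\mathcal K}\newcommand\cQ{\mathcal Q}
\newcommand\cS{\mathcal S}\newcommand\cN{\mathcal N}
\newcommand\bH{\mathbf H}\newcommand\bF{\mathbf F}
\renewcommand\Re{\operatorname{Re}}
\DeclareMathOperator\Sym{Sym}\DeclareMathOperator\av{av}

\begin{document}
\title[Ergodic averages for the quintic NLS]{Ergodic averages for the flow of the quintic nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove an asymptotic form of the ergodic hypothesis for the Gibbs measure of the defocusing quintic NLS on the circle. It holds at fixed mean mass as the temperature tends to infinity, and at fixed temperature as the mean mass tends to zero. The infinite time average of a polynomial in a vanishing proportion of the excited modes approaches its ensemble average. In particular, most individual solutions reach equipartition. For arbitrary polynomials of bounded degree in the excited modes, we find the relaxation time and all the quantities which survive on that time scale. The proof relies on a positive commutator estimate for the Liouville operator.
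\end{abstract}
\maketitle

\section{Introduction}
\subsection{}
Planchon, Tzvetkov and Visciglia \cite{PTV} proved that a family of gaussian measures is quasi-invariant under the flow of the 1d quintic NLS. Their work is motivated by the absence of higher order conservation laws for this equation. One expects the same absence to have a long time consequence: a typical solution should forget its initial datum, apart from the values of a few first integrals. Neither invariance nor quasi-invariance of a measure gives such information, since both also hold for the linear equation. In this paper we prove this loss of memory for the Gibbs measure, in the limit where many modes are excited. The equation is not truncated, renormalized or randomly forced, and the time interval may be infinite.

\subsection{Time averages for the linear equation}
Let $\T=\R/2\pi\Z$, with its normalized measure. For $\theta>0$ and $N\geq2$, let $\mu$ be the law of
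\begin{equation}\label{data}
u=\sum_{k\in\Z}u_ke^{ikx},\qquad u_k=\Big(\frac{\theta}{N^2+k^2}\Big)^{1/2}g_k,
\end{equation}
where the $g_k$ are independent complex gaussians with $\mathbb E|g_k|^2=1$. Here $\theta$ is the temperature and $N$ measures the number of excited modes. The mean mass is
$$m=\sum_k\frac{\theta}{N^2+k^2}\sim\frac{\pi\theta}{N}.$$
For $\theta=2$, all these measures are equivalent to the measure $\mu_1$ of \cite{PTV}.

The linear Schr\"odinger flow preserves $\mu$, but it also preserves each action $|u_k|^2$. The time averages of the actions therefore remain far from their expectations:
\begin{equation}\label{linear}
\int\sum_k\Big||u_k|^2-\frac\theta{N^2+k^2}\Big|\,d\mu=\frac{2m}e .
\end{equation}

\subsection{Time averages for the defocusing quintic NLS}
We now turn to
\begin{equation}\label{NLS}
(i\partial_t+\partial_x^2)u=|u|^4u,\qquad t\in\R,\ x\in\T .
\end{equation}
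Let $\rho$ be the probability measure proportional to $\exp(-\frac1{3\theta}\int|u|^6)\,d\mu$. By the work of Bourgain \cite{B94}, following Lebowitz, Rose and Speer \cite{LRS}, equation \eqref{NLS} has a flow $\Phi(t)$ which is defined $\rho$-almost everywhere and preserves $\rho$. Its trajectories are continuous in $H^s$ for $s<1/2$. We set
$$\langle F\rangle_t=\frac1t\int_0^tF\circ\Phi(s)\,ds,\qquad \langle F\rangle_\infty=\lim_{t\to\infty}\langle F\rangle_t .$$
Thus $\langle F\rangle_\infty$ is the conditional expectation of $F$ given all measurable first integrals.

Throughout the paper we consider an arbitrary sequence of parameters such that
\begin{equation}\label{regime}
N\to\infty,\qquad m\ \text{ is bounded}.
\end{equation}
This includes the high temperature limit at any fixed $m$, and the small mass limit at any fixed $\theta$. Observables and times may vary along the sequence, so all our statements are uniform with respect to them. The relaxation time will be
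$$T=\frac{N^3}{\theta^2\sqrt{\log N}}\sim\frac{\pi^2N}{m^2\sqrt{\log N}} .$$
Let $\cP_{d,K}$ be the space of polynomials of degree at most $d$ in the variables $u_k,\bar u_k$, $|k|\leq KN$.

\begin{theorem}\label{th1}
Fix $d$ and $K$. Assume \eqref{regime}, and let $t\in(0,\infty]$ satisfy $t/T\to\infty$.

\noindent{\rm (i)} If $F\in\cP_{d,K}$ depends on $o(N)$ modes, then
$$\Big\|\langle F\rangle_t-\int F\,d\rho\Big\|_{L^2(\rho)}=o\big(\|F\|_{L^2(\rho)}\big).$$
In particular, in contrast with \eqref{linear},
\begin{equation}\label{equip}
\int\sum_k\Big|\big\langle|u_k|^2\big\rangle_t-\frac\theta{N^2+k^2}\Big|\,d\rho=o(m).
\end{equation}

\noindent{\rm (ii)} Fix a probability density $f$ with respect to the gaussian measure on $\mathbb C^r$. Let $k_1,\dots,k_r\in[-KN,KN]$ be distinct and let $d\sigma=f(g_{k_1},\dots,g_{k_r})\,d\mu$. Then $\frac1t\int_0^t\Phi(s)_*\sigma\,ds-\rho$ tends to zero in total variation.
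\end{theorem}

An observable which involves a positive proportion of the modes also feels the conservation laws. These include the mass and the momentum,
$$M=\sum_k|u_k|^2,\qquad P=\lim_{\Lambda\to\infty}\sum_{|k|\leq\Lambda}k|u_k|^2,$$
where the limit is taken in $L^2(\mu)$ (see also \cite{OQ}). The energy is almost surely infinite. We also need
$$W=\sum_k(-1)^k|u_k|^2,\qquad Z=\sum u_{k_1}\bar u_{k_2}u_{k_3}\bar u_{k_4}u_{k_5}\bar u_{k_6}.$$
The last sum runs over the nontrivial resonances, namely the solutions of
$$\sum(-1)^ik_i=\sum(-1)^ik_i^2=0,\qquad\{k_1,k_3,k_5\}\cap\{k_2,k_4,k_6\}=\emptyset .$$
Let $\pi_d$ be the orthogonal projection in $L^2(\mu)$ onto the polynomials in $M,P,W,Z$ whose degree in $(u,\bar u)$ is at most $d$. Our main result says that nothing else survives.

\begin{theorem}\label{th2}
Fix $d$ and $K$. Assume \eqref{regime}, and let $t\in(0,\infty]$ satisfy $t/T\to\infty$. Then
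$$\sup_{0\neq F\in\cP_{d,K}}\frac{\|\langle F-\pi_dF\rangle_t\|_{L^2(\rho)}}{\|F\|_{L^2(\rho)}}\longrightarrow0 .$$
\end{theorem}

With $t=\infty$, this means that every first integral of unit $L^2(\rho)$ norm, however irregular, is asymptotically orthogonal to $F-\pi_dF$ for normalized $F$. For example, let $F=\sum\varphi(k/N)|u_k|^2$ with $\varphi\in C_c(\R)$. Then $\langle F\rangle_\infty$ is an affine function of $M$ and $P$, up to an error which is small compared with the standard deviation of $F$.

Neither the time scale nor the list $M,P,W,Z$ can be reduced. We show in Section \ref{s4} that the actions do not move during times $o(T)$, and that $W$ and $Z$ do not move during times $O(T)$.

We do not prove that any single measure $\rho$ is ergodic on the level sets of $(M,P)$, and we do not know what happens to $W$ and $Z$ on longer time scales.

The main step in the proof is a statement which no longer involves time. Let $D$ be $T$ times the derivative along the resonant vector field $i\dot u_k=\frac13\partial Z/\partial\bar u_k$.

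\begin{theorem}\label{th3}
Let $N\to\infty$, let $F\in\cP_{d,K}$ be bounded in $L^2(\mu)$, and let $\delta>0$. Then there are $d',K'$ and, along a subsequence, polynomials $h\in\cP_{d',K'}$, bounded in $L^2(\mu)$, such that
$$\|F-\pi_dF-Dh\|_{L^2(\mu)}\leq\delta .$$
\end{theorem}

Let us explain the mechanism. In the limit, $D=B-B^*$, where $B$ raises the degree by four: it replaces one wave by five waves resonant with it. We prove that
$$[B^*,B]\geq0,$$
and that the kernel of this commutator is generated by $M,P,W,Z$. Roughly speaking, five waves have more ways to collide than the single wave they came from. The precise form of this remark is the explicit inequality of Lemma \ref{ineq}. The mean degree of an observable is then a convex function of time, and a virial argument excludes all other invariant vectors.

We next compare these results with earlier work. Equipartition along individual orbits is the question raised by Fermi, Pasta and Ulam \cite{FPU}. For NLS on the circle, the long time results we know for typical data go in the opposite direction. Bambusi, Maiocchi and Turri \cite{BMT} proved approximate conservation of the actions for Gibbs data at low temperature. Biasco, Corsi, Gentile and Procesi \cite{BCGP} obtained large sets of small almost periodic solutions in the presence of a convolution potential. In higher dimensions, kinetic limits were derived by Lukkarinen and Spohn \cite{LS} and by Deng and Hani \cite{DH}. Quintic equations with random data are studied in \cite{BBKKS,dS,Za}. In the regime \eqref{regime} the dynamics is governed by exact resonances, and we do not use a kinetic equation. To our knowledge, equipartition was not known for \eqref{NLS} in any regime.

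Several tools are borrowed. The splitting of a generator into creation and annihilation parts is used, for instance, in \cite{GP}. The way we estimate contractions of tensors comes from \cite{DNY}. The logarithmic count of resonances is a case of \cite{HB}, and appears for NLS in \cite{FGH}. Positive commutators go back to \cite{Mo}; see \cite{GGM} for commutators which, like ours, are not controlled by the generator. The idea of following the growth of the degree is close to the study of operator growth in physics \cite{PCASA}.

In Section \ref{s2} we deduce Theorem \ref{th2} from Theorem \ref{th3}, which is proved in Section \ref{s3}. Section \ref{s4} contains the proof of Theorem \ref{th1} and of the remarks on optimality.

\section{Reduction to the resonant vector field}\label{s2}
Implicit constants may depend on the degrees, on $K$, on $\sup m$ and on a small $\eta>0$. We write $\|\cdot\|$ for the norm of $L^2(\mu)$. On polynomials of bounded degree, all $L^p(\mu)$ norms with $p<\infty$ are uniformly equivalent \cite{Ja}. The $\mu$-expectation of $\frac1{3\theta}\int|u|^6$ is $2m^3/\theta\to0$. Hence $d\rho/d\mu$ is at most $1+o(1)$ and tends to $1$ in probability, and $\|F\|_{L^2(\rho)}\sim\|F\|$ for such polynomials.

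\subsection{Notation and counting}
A \emph{particle} is a couple $q=(k,\iota)\in\Z\times\{\pm1\}$. We put $\bar q=(k,-\iota)$, $g_{(k,1)}=g_k$, $g_{(k,-1)}=\bar g_k$, and
$$w(\kappa)=(1+\kappa^2)^{-1},\qquad w_q=w(k/N),\qquad v_q=w_q^{2/3}.$$
Note that $\sum_qv_q\lesssim N$. The \emph{class} of a tuple of particles is $\sum\iota_i(1,k_i,k_i^2)$. Its three coordinates are called charge, momentum and energy. A tuple is \emph{neutral} if its class is zero, and \emph{reduced} if it contains no pair $q,\bar q$. A neutral $4$-tuple consists of two such pairs. A \emph{collision} is a $5$-tuple $\mathbf q$ which has the class of a particle $p=p(\mathbf q)$, and for which $(\bar p,\mathbf q)$ is reduced.

If a $5$-tuple has the class of $(k,\iota)$ and is ordered with alternating signs, its frequencies are
\begin{equation}\label{param}
k_i=k+a_i,\qquad a=(y_1,\ y_1-x_1,\ y_2-x_1,\ y_2-x_1-x_2,\ -x_1-x_2),
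\end{equation}
where $x,y\in\Z^2$ and $x\cdot y=0$. This parametrization is a bijection.

For a tuple $I$, let $\mathbf v(I)=\sum_{b\in I}\prod_{q\in I\setminus b}v_q$, with $\mathbf v(\emptyset)=1$. Let $n_j$ be the sum of $\mathbf v(I)$ over the $j$-tuples of a given class, and let $n_j'$ be the same sum over reduced tuples. We call a class \emph{special} if it is zero or is the class of a particle.

\begin{lemma}\label{count}
Uniformly in the class, the following bounds hold.

\noindent{\rm (i)} $n_j'\lesssim1$ for $j\leq2$, and $n_j'\lesssim N^{j-3+\eta}$ for $3\leq j\leq6$.

\noindent{\rm (ii)} The same bounds hold for $n_j$ if $j\notin\{2,3,4\}$ or if the class is not special. In all cases $n_2,n_3\lesssim N$ and $n_4\lesssim N^2$.

\noindent{\rm (iii)} The equation $x\cdot y=0$ has $O(N^2\log N)$ solutions in any cube of side $O(N)$ in $\Z^4$. Hence $n_5\lesssim N^2\log N$ for the class of a particle.
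\end{lemma}

\begin{proof}
The weights are summable over intervals of length $N$, so we may count in cubes of side $O(N)$. A reduced $2$-tuple is determined up to order by its class. A reduced $3$-tuple of given class is determined by an integer point on $X^2+XY+Y^2=r$, or on $XY=r\neq0$, in a square of side $O(N)$. As in \cite{B93}, there are $O(N^\eta)$ such points. Indeed, the divisor bound applies when $|r|\leq N^{10}$. Otherwise the curvature is $O(N^{-5})$, and three such points would span a nondegenerate lattice triangle of area less than $1/2$.

Each further variable costs a factor $N$, which proves (i). Removing pairs gives $n_j\lesssim\sum_iN^in'_{j-2i}$, and (ii) follows.

In (iii), there are $O(N^2)$ solutions with $x=0$ or $y=0$. For a primitive $e\in\Z^2$, let $r(e)$ be the number of nonzero multiples of $e$ in a given square of side $O(N)$. Then
$$\sum_er(e)^2\lesssim N^2+\sum_{|e|\lesssim N}(N/|e|)^2\lesssim N^2\log N .$$
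We conclude by the Cauchy--Schwarz inequality, since $x\in\Z e$ and $y\in\Z e^\perp$ for some $e$.
\end{proof}

\subsection{The Liouville operator}
Let $\partial_q=\partial/\partial g_q$, and let $\partial_q^*$ be its adjoint in $L^2(\mu)$. These are annihilation and creation operators, and multiplication by $g_q$ is $\partial_q^*+\partial_{\bar q}$. The Wick monomials $\partial^*_{q_1}\cdots\partial^*_{q_n}1$ form an orthogonal basis, and each of them has a class.

We define a stronger Hilbert norm $\|\cdot\|_*$ by multiplying the squared norm of each Wick monomial by $\prod w_{q_i}^{-1/3}$. Let $\cP_d$ be the completion, in this norm, of the polynomials of degree at most $d$. The norms $\|\cdot\|$ and $\|\cdot\|_*$ are uniformly equivalent on $\cP_{d,K}$. In this section, operator norms are taken from $\cP_d$ to $\cP_{d+4}$.

Let $\cL$ be the derivative along \eqref{NLS}. On polynomials of charge $Q$ we write
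$$\cL=\cL_0-6iQM^2+\cV,\qquad\cV=\sum_{\Omega\in\Z}\cV_\Omega .$$
Here $\cL_0$ multiplies a monomial of energy $E$ by $-iE$, and $\cV_\Omega$ shifts the energy by $\Omega$. For $\Omega\neq0$, let $\cV_\Omega''$ be the part of the normally ordered operator $\cV_\Omega$ which contains no creation operator. We set $\cV_0''=0$ and $\cV'_\Omega=\cV_\Omega-\cV''_\Omega$.

The operator $D$ is given by
$$D=\frac{-i}{10N\sqrt{\log N}}\sum_{\text{collisions }\mathbf q}\iota_p\Big(\frac{w_{q_1}\cdots w_{q_5}}{w_p}\Big)^{1/2}g_{q_1}\cdots g_{q_5}\,\partial_p,\qquad p=p(\mathbf q).$$
Let $B$ be obtained by replacing each $g_{q_i}$ with $\partial_{q_i}^*$, and let $B^*$ be its formal adjoint in $L^2(\mu)$.

\begin{proposition}\label{bounds}
We have $D=O(1)$ and
$$D=B-B^*+O(N^{-1/4}),\qquad\cV_0=T^{-1}D+O(m^2/N).$$
Moreover $\cV'_\Omega=O(m^2N^{-1+\eta})$ and $\cV''_\Omega=O(m^2N^{-1/2+\eta})$, uniformly in $\Omega$. The sums $\cV'$ and $\cV''$ of these operators are $O(m^2N^{1/2})$.
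\end{proposition}

\begin{proof}
We use the Wick expansion $|u|^4u={:}|u|^4u{:}+6m\,{:}|u|^2u{:}+6m^2u$. It shows that, for $\Omega\neq0$, $\cV_\Omega$ is a finite sum of normally ordered operators which annihilate a tuple $I$ and create a tuple $O$, with $\ell=|I|+|O|\in\{4,6\}$. The classes of $I$ and $O$ differ by $(0,0,\Omega)$.

Let $p\in I$ be the particle which is differentiated. Once the weights in $\|\cdot\|_*$ are included, the square of the kernel is bounded by a constant times
$$m^4N^{2-\ell}\,v_p^{-1}\prod_{q\in I\setminus p}v_q^2\prod_{q\in O}v_q\lesssim m^4N^{2-\ell}\,\mathbf v(I)\,\mathbf v(O).$$
The inequality holds because conservation of momentum provides another particle $b$ with $v_b\lesssim v_p$. The kernel splits into blocks according to the class of $I$. Its squared operator norm is therefore $O(m^4N^{2-\ell}\sup n_{|I|}n_{|O|})$.

Since $\Omega\neq0$, at most one of the two classes is special, and neither is special when $|I|=|O|=2$. By Lemma \ref{count}, $n_{|I|}n_{|O|}$ is $O(N^{\ell-4+\eta})$ if $O\neq\emptyset$, and $O(N^{\ell-3+\eta})$ if $O=\emptyset$. If the energy is left free, the corresponding bound is $O(N^{\ell-1})$. This proves the last assertions, apart from the term $\Omega=0$.

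The same argument applies to $D$, for which $I$ and $O$ are reduced. The part $D_j$ with $|I|=j$ is $O(1)$ for $j=1,5$, and $O(N^{-1/2+\eta})$ for $j=2,3,4$. Each real resonant term of $Z$ generates a divergence free vector field which preserves $\sum(N^2+k^2)|u_k|^2$, the sum being over the modes involved. Hence $D$ is skew-symmetric in $L^2(\mu)$. Comparing degrees, we get $D_5=-D_1^*=-B^*$ and $D_6=0$.

Finally, the trivial resonances contribute
$$\Big(6M^2-3\sum_j|u_j|^4-6M|u_k|^2+4|u_k|^4\Big)u_k$$
to the $k$-th coefficient of $|u|^4u$. The first term has been removed from $\cV$. Multiplication by $|u_k|^2$ has norm $O(mv_k/N)$, so multiplication by $M$ is $O(m)$ and multiplication by $\sum|u_j|^4$ is $O(m^2/N)$. The operator $u_k\partial_{u_k}-\bar u_k\partial_{\bar u_k}$ multiplies a Wick monomial by its net charge at the frequency $k$. This charge is nonzero for at most $d$ values of $k$, and is unchanged under multiplication by actions. Schur's test therefore bounds the contribution of the last two terms by $O(m^2/N)$.
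\end{proof}

If $F\in\cP_d$ and $\cL_0F\in L^2(\mu)$, then
\begin{equation}\label{chain}
F\circ\Phi(t)-F=\int_0^t(\cL F)\circ\Phi(s)\,ds,\qquad\text{so that}\quad\|\langle\cL F\rangle_t\|_{L^2(\rho)}\lesssim\|F\|/t .
\end{equation}
This is the chain rule when $F$ depends on finitely many modes. The general case follows by truncating the Wick expansion and using Proposition \ref{bounds}.

\subsection{Normal form}
\begin{proposition}\label{nf}
Let $Q,E_0\in\Z$ and $\omega=E_0+6QM^2$. Let $F\in\cP_d$ have charge $Q$, with $\|F\|_*\lesssim1$. The following holds with errors measured in $L^2(\mu)$.

\noindent{\rm (i)} If $F$ has energy $E_0$, there is $F^\sharp=F+o(1)$ such that
$$\cL F^\sharp=-i\omega F^\sharp+T^{-1}DF+o(T^{-1}).$$

\noindent{\rm (ii)} If $|E_0+6Qm^2|\leq1/2$ and $F$ has no component of energy $E_0$, then $F=\cL h+o(1)$ with $\|h\|\lesssim1$.

\noindent Formula \eqref{chain} applies to $F^\sharp$ and to $h$.
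\end{proposition}

\begin{proof}
Let $\omega_0=0$ in case (i), and $\omega_0=E_0+6Qm^2$ in case (ii). Write $G_E$ for the component of energy $E$ of $G$, and set
$$|G|_1=\sum_E\|G_E\|_*,\qquad\cR G=\sum_{E\neq E_0}\frac{G_E}{i(E-E_0+\omega_0)} .$$
Splitting the sum at $|E-E_0|=N^{10}$ gives
$$|\cR G|_1\lesssim\log N\,\sup_E\|G_E\|_*+N^{-5}\|G\|_* .$$
Proposition \ref{bounds} then implies
\begin{equation}\label{RV}
|\cR\cV G|_1\lesssim m^2N^{-1/2+2\eta}|G|_1,\qquad|\cR\cV'G|_1\lesssim m^2N^{-1+2\eta}|G|_1 .
\end{equation}
Put $\cL_1=\cL_0+iE_0-i\omega_0$ and $G^\sharp=\sum_{j=0}^4(\cR\cV)^jG$. Then
\begin{equation}\label{telescope}
(\cL_1+\cV)G^\sharp=\cL_1G+\sum_{j=0}^3\big(\cV(\cR\cV)^jG\big)_{E_0}+\cV(\cR\cV)^4G .
\end{equation}
The last term and the terms $j=2,3$ are $O(m^2N^{-5/4}|G|_1)$.

In case (i), take $G=F$. The term $j=0$ is $\cV_0F=T^{-1}DF+o(T^{-1})$. In the term $j=1$, the contributions which contain $\cV'$ are $O(m^2N^{-5/4})$ by \eqref{RV}. The remaining one is
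$$\sum_{\Omega\neq0}(i\Omega)^{-1}\cV''_{-\Omega}\cV''_\Omega F=0,$$
because annihilation operators commute. Since $\cL=\cL_1+\cV-i(\omega-\omega_0)$, this proves (i).

In case (ii), take $G=-\cR F$ and $h=G^\sharp$. Then $|G|_1\lesssim1$, and the right side of \eqref{telescope} is $F+o(1)$. Also $\omega-\omega_0=6Q(M^2-m^2)$ tends to zero in $L^4(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $F\in\cP_{d,K}$ with $\|F\|=1$. We treat the components of $F$ of different charges separately. For the charge $Q$, let $E_0$ be an integer nearest to $-6Qm^2$. By Proposition \ref{nf}(ii) and \eqref{chain}, the energies $E\neq E_0$ contribute $o(1)$ to the time average. Let $F_Q$ be the remaining component, of charge $Q$ and energy $E_0$.

Suppose that $Q\neq0$ and fix a large $r$. The variable $\sqrt N(M^2-m^2)/m^2$ converges in law to a nondegenerate gaussian, while $T^{-1}=o(m^2/\sqrt N)$. Hence $\mu(|\omega|<r/T)\to0$. Since $\omega$ is conserved, \eqref{chain} applies to
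$$h=i\omega^{-1}\mathbf 1_{|\omega|\geq r/T}\,F_Q^\sharp .$$
We have $\|h\|\lesssim T$ and $\cL h=F_Q+O(1/r)+o(1)$. Since $r$ is arbitrary, $\langle F_Q\rangle_t\to0$.

The functions $M,P,W,Z$ have zero charge and energy, so $\pi_dF=\pi_dF_0$. Given $\delta>0$, Theorem \ref{th3} provides, along a subsequence, $h$ with $\|F_0-\pi_dF_0-Dh\|\leq\delta$. As $D$ preserves charge and energy, we may assume that both vanish for $h$. Then $Dh=T\cL h^\sharp+o(1)$, and \eqref{chain} gives
$$\|\langle F_0-\pi_dF_0\rangle_t\|_{L^2(\rho)}\leq\delta+O(T/t)+o(1).$$
This applies to any subsequence and any $\delta$, which proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{th3}}\label{s3}
\subsection{The collision frequency}
We write $\mathrm e(\xi)=e^{2\pi i\xi}$. Let $\lambda$ be the measure $\delta(x\cdot y)\,dx\,dy$ on $\R^4$. It is the image of $dr\,dr'\,d\vartheta$, $\vartheta\in[0,\pi)$, under
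$$x=r(\cos\vartheta,\sin\vartheta),\qquad y=r'(-\sin\vartheta,\cos\vartheta).$$
In particular it gives no mass to affine hyperplanes.

\begin{lemma}\label{equi}
Fix an integer $b\geq1$ and a residue class modulo $b$ in $\Z^4$ which contains a solution of $x\cdot y=0$. There is $c>0$ such that, for $\varphi\in C_c(\R^4)$,
$$\frac1{N^2\log N}\sum\varphi(x/N,y/N)\longrightarrow c\int\varphi\,d\lambda,$$
where the sum runs over the solutions in this class. The same holds if we keep only collisions.
\end{lemma}

\begin{proof}
By Lemma \ref{count} we may assume that $\varphi$ is smooth. A nonzero solution is of the form $(se,s'e^\perp)$, with $e$ primitive and unique up to sign. Fix $e,s,s'$ modulo $b$. For $|e|\lesssim N$, the sum over $s,s'$ is a Riemann sum, equal to
$$\frac{N^2}{b^2|e|^2}\iint\varphi\Big(\frac{re}{|e|},\frac{r'e^\perp}{|e|}\Big)\,dr\,dr'+O\Big(\frac N{|e|}\Big).$$
The errors add up to $O(N^2)$. By M\"obius inversion, if a residue class contains a primitive vector, then its primitive vectors have the same positive density in all sectors. Partial summation in $|e|$ gives the result. Only $O(N^2)$ of the solutions fail to be collisions.
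\end{proof}

For $\kappa\in\R$, put $\kappa_i=\kappa+a_i$ as in \eqref{param}, and
$$d\nu_\kappa=c_0\,\frac{w(\kappa_1)\cdots w(\kappa_5)}{w(\kappa)}\,d\lambda,\qquad\gamma(\kappa)=\int d\nu_\kappa .$$
The constant $c_0>0$ will be fixed later. The next inequality, which does not depend on it, is the source of positivity.

\begin{lemma}\label{ineq}
The function $\gamma$ is continuous, positive and bounded. For every $\kappa\in\R$,
\begin{equation}\label{star}
\int\frac{d\nu_\kappa}{\gamma(\kappa_1)+\dots+\gamma(\kappa_5)}\leq\frac56 .
\end{equation}
\end{lemma}

\begin{proof}
Write $w_i=w(\kappa_i)$, $\tau=\kappa_2^2+\kappa_4^2$ and $E=\kappa^2+\tau$. For fixed $\kappa_2,\kappa_4$, the point $(\kappa_1,\kappa_3,\kappa_5)$ lies on the circle where the sum is $\kappa+\kappa_2+\kappa_4$ and the sum of squares is $E$. Let $\av$ denote the uniform average on this circle. By the coarea formula, we may choose $c_0$ in this proof so that
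$$\int\varphi\,d\nu_\kappa=(1+\kappa^2)\iint w_2w_4\,\av(w_1w_3w_5\,\varphi)\,d\kappa_2\,d\kappa_4 .$$
Since $w_1w_3w_5\leq(1+E)^{-1}$, we have $\gamma\leq\pi^2$. Continuity follows from dominated convergence in the definition of $\nu_\kappa$.

On the circle, only the coefficient $e_3$ of
$$(X-\kappa_1)(X-\kappa_3)(X-\kappa_5)=X^3-e_1X^2+e_2X-e_3$$
varies. It is an affine function of $\cos3\vartheta$, where $\vartheta$ is the angle, and it is extremal when there is a double root. If $f$ is a positive affine function of $\cos3\vartheta$, then
\begin{equation}\label{geom}
\av(1/f)=(\max f\cdot\min f)^{-1/2}.
\end{equation}

\emph{Step 1: we show that $\gamma\geq\frac{5\pi}8w$.} The arithmetic--geometric mean inequality gives $w_2w_4\geq(1+\tau/2)^{-2}$ and
$$w_1w_3w_5\geq(1+E/3)^{-3}\geq(1+\kappa^2/3)^{-3}(1+\tau/3)^{-3}.$$
It also gives $(1+\tau/2)^2(1+\tau/3)^3\leq(1+2\tau/5)^5$. Therefore
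$$\gamma(\kappa)\geq\frac{1+\kappa^2}{(1+\kappa^2/3)^3}\,\pi\int_0^\infty\frac{d\tau}{(1+2\tau/5)^5}=\frac{5\pi}8\,\frac{1+\kappa^2}{(1+\kappa^2/3)^3}.$$
This is enough when $\kappa^2\leq18$, since then $(1+\kappa^2)^2\geq(1+\kappa^2/3)^3$.

For $\kappa^2\geq18$, we keep only the region $|\kappa_2|,|\kappa_4|\leq1$. The function
$$(w_1w_3w_5)^{-1}=(e_1-e_3)^2+(1-e_2)^2$$
is convex in $e_3$, so it lies below its chord. The double roots at the two ends are the critical points of $(X-\kappa)(X-\kappa_2)(X-\kappa_4)$, and one of them lies between $\kappa_2$ and $\kappa_4$. One end value is thus at most $4(1+E)$, and the other is at most $(1+E/3)^3$. Using \eqref{geom} and $E\leq\kappa^2+2$, we get
$$\gamma(\kappa)\geq\frac{\pi^2}4\cdot\frac{3\sqrt3}2\cdot\frac{1+\kappa^2}{(5+\kappa^2)^2}\geq4w(\kappa).$$

\emph{Step 2: we bound $\int(w_1+\dots+w_5)^{-1}d\nu_\kappa$.} Let
$$\sigma=\kappa_1^2\kappa_3^2+\kappa_1^2\kappa_5^2+\kappa_3^2\kappa_5^2=e_2^2-2e_1e_3 .$$
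This is a nonnegative affine function of $\cos3\vartheta$, and $\max\sigma\geq E^2/4$. Indeed, the circle contains a point $(\alpha+\beta,\alpha+\beta,\alpha-2\beta)$ with $\alpha\beta\geq0$. The squares $(X,X,Y)$ of its coordinates satisfy $Y\leq4X$, and so $X^2+2XY\geq(2X+Y)^2/4$. Next,
\begin{align*}
\frac{w_1+\dots+w_5}{w_1w_3w_5}&\geq3+2E+\sigma+(w_2+w_4)(1+E+\sigma)\\
&\geq(2+w_2+w_4)(1+E+\sigma/2).
\end{align*}
Put $z=1+E$, so that $1+\kappa^2=z-\tau$ and $z+E^2/8\geq z(z+6)/8$. By \eqref{geom},
$$(1+\kappa^2)\,\av\frac1{1+E+\sigma/2}\leq\frac{\sqrt8\,(z-\tau)}{z\sqrt{z+6}}\leq\Big(\frac{32}{27(1+\tau)}\Big)^{1/2}.$$
For the last step, note that $(z-\tau)^2(1+\tau)$ is at most $z^2$ if $1\leq z\leq2$, and at most $\frac4{27}(z+1)^3$ if $z\geq2$. In both cases it is at most $\frac4{27}z^2(z+6)$.

Finally $w_2+w_4\geq4/(2+\tau)$, and the mean of $w_2w_4$ on the circle $\kappa_2^2+\kappa_4^2=\tau$ equals $2(2+\tau)^{-1}(1+\tau)^{-1/2}$. Hence
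$$\int\frac{d\nu_\kappa}{w_1+\dots+w_5}\leq\pi\sqrt{\frac{32}{27}}\int_0^\infty\frac{d\tau}{(1+\tau)(4+\tau)}=\pi\sqrt{\frac{32}{27}}\,\frac{\log4}3 .$$
Together with Step 1, this bounds the left side of \eqref{star} by $\frac8{15}\sqrt{32/27}\,\log4<0.81$.
\end{proof}

\subsection{The limit space}
Let $H=\ell^2(\Z\times\{\pm1\})$. The $n$-th Wiener chaos is identified with the symmetric part of $H^{\otimes n}$. We fix a nonprincipal ultrafilter on our sequence of parameters, and take all limits along it.

Consider the bounded sequences in $H^{\otimes n}$ which are supported, for some $K$, in $\{|k_i|\leq KN\}$. We equip them with the limit of the scalar products. Let $\bH_n$ be the Hilbert space obtained after taking the quotient by null sequences and completing. Let $\bF_n$ be its symmetric part, let $\bF=\bigoplus_n\bF_n$, and let $\cN$ be the operator equal to $n$ on $\bF_n$. Multiplication by $\gamma(k_i/N)$ is denoted by $\gamma_i$. It is bounded and injective on $\bH_n$. We set $\Gamma_S=\sum_{i\in S}\gamma_i$ and $\Gamma=\sum_{i\leq n}\gamma_i$.

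We call an operator $H\to H^{\otimes5}$ \emph{admissible} if it has the form
\begin{equation}\label{adm}
f\longmapsto(N^2\log N)^{-1/2}\,\mathbf 1_{\mathbf q\text{ is a collision}}\;\varphi(\mathbf q)f(p(\mathbf q)),
\end{equation}
where $\varphi$ is a fixed continuous, compactly supported function of the variables $(k_i/N,\iota_i)$. Let $C$ be given by \eqref{adm} with $\varphi=-i\frac{\sqrt{120}}{10}\iota_p(\prod w_{q_i}/w_p)^{1/2}$. By Lemma \ref{count}(iii), on each set $\{|k|\leq KN\}$ it is a uniform limit of admissible operators. By Lemma \ref{equi}, we can fix $c_0$ so that $C^*C=\gamma$ in the limit.

For a set $S$ of five indices, $C_S:\bH_n\to\bH_{n+4}$ applies $C$ to one variable, which we call $p$, and puts the result in the positions $S$. On $\bF_n$ we have
\begin{equation}\label{B}
B=c_n\Sym C_S,\qquad c_n^2=n\binom{n+4}5 .
\end{equation}
By Proposition \ref{bounds}, $D=B-B^*$ on the finite vectors of $\bF$, that is, the vectors of bounded degree.

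Two spaces of neutral tuples will play a special role. For $\xi\in\mathbb Q/\Z$, let $\cS_2^\xi\subset\bH_2$ and $\cS_6^\xi\subset\bH_6$ be the closed spans of the sequences
$$N^{-1/2}\,\mathbf 1_{q_2=\bar q_1}\,\mathrm e(\xi k_1)\varphi,\qquad(N^3\log N)^{-1/2}\,\mathbf 1_{\text{neutral, reduced}}\;\mathrm e(\xi k_i)\varphi,$$
where $\varphi$ is as above and $1\leq i\leq6$. Spaces with different $\xi$ are orthogonal, as one sees by summing first over a common translation of the frequencies. We set $\cS_j=\bigoplus_\xi\cS_j^\xi$. For a set $U$ of $2$ or $6$ indices, $\Pi_U$ is the projection of $\bH_n$ onto $\cS_{|U|}\otimes\bH_{n-|U|}$, the first factor being in the positions $U$. For a set $S$ of $5$ indices, $\Pi_S$ is the projection onto the closed span of the ranges of the operators $C'_S$, with $C'$ admissible. The letters $U$ and $S$ will always denote sets of these sizes.

All these projections commute with the $\gamma_i$, and $\Pi_SC_S=C_S$. An admissible operator, acting on one variable, maps $\cS_2^\xi$ to $\cS_6^\xi$. By Lemma \ref{equi}, its adjoint maps $\cS_6^\xi$ to $\cS_2^\xi$. Thus, for $C'$ admissible or equal to $C$,
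\begin{equation}\label{inter}
C_S'\,\Pi_{\{p,j\}}=\Pi_{S\cup\{j\}}\,C_S',\qquad j\notin S .
\end{equation}
In particular $\Pi_S$ commutes with $\Pi_{S\cup\{j\}}$. We put
$$\Pi_S^0=\Pi_S\Big(1-\sum_{j\notin S}\Pi_{S\cup\{j\}}\Big).$$

\subsection{Overlapping collisions}
The next lemma says that a particle belongs to at most one of the clusters we have introduced.

\begin{lemma}\label{overlap}
{\rm (i)} $\Pi_U\Pi_{U'}=0$ if $U$ and $U'$ are distinct and intersect.

\noindent{\rm (ii)} $\Pi_U\Pi_S=0$ if $U$ and $S$ intersect and $S\not\subset U$.

\noindent{\rm (iii)} $\Pi_{S'}\Pi_S=0$ if $1\leq|S\cap S'|\leq3$.

\noindent{\rm (iv)} If $S'\setminus S=\{j\}$ and $C',C''$ are admissible, then $(C''_{S'})^*C'_S$ vanishes on the kernel of $\Pi_{\{p,j\}}$. Hence $\Pi_{S'}\Pi_S^0=0$.

Consequently, for each $i$, the projections $\Pi_U$ with $i\in U$ and $\Pi_S^0$ with $i\in S$ are mutually orthogonal.
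\end{lemma}

\begin{proof}
A tensor defines an operator whenever its variables are split into two nonempty groups. By Lemma \ref{count}, the six-variable kernel of an admissible operator has norm $O(1)$ for the splittings $1+5$, and $o(1)$ for the others. The generators of $\cS_2$ and $\cS_6$ have norm $o(1)$ for every splitting.

In (i) and (ii), if a set of size two is contained in the other set, then the supports are disjoint. In all other cases, call $\mathbf z$ the shared variables, and call $\mathbf x$, $\mathbf y$ the remaining variables of the two sets. These three groups are nonempty. In (iii), the operator $(C''_{S'})^*C'_S$ is the composition of the map $\mathbf y\to(p',\mathbf z)$ defined by $C''$ with the map $(p,\mathbf z)\to\mathbf x$ defined by $C'$. Both have norm $o(1)$. In (i) and (ii) the same factorization holds, with one factor $o(1)$ and the other $O(1)$.

In (iv), $\mathbf x$ and $\mathbf y$ are single particles, and we have an operator from functions of $(p,\mathbf y)$ to functions of $(p',\mathbf x)$ which preserves the class. The blocks of nonzero class have bounded size, and their entries are $O(n_4'/N^2)=o(1)$.

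On the neutral block, the kernel is a sum over the reduced neutral $6$-tuples with two prescribed particles. By \eqref{param}, the difference of their frequencies may be taken to be $x_1$ or $y_1$, according to their signs. The two cases are symmetric. By Schur's test, we may add the trivial resonances and approximate the amplitude uniformly by sums of products. We are reduced to operators of the form $\chi(k/N)\,\mathfrak m\,\chi'(k/N)$, where $\chi,\chi'\in C_c(\R)$ and $\mathfrak m$ is the convolution on $\Z$ with symbol
$$\mathfrak m(\alpha)=\frac1{N^2\log N}\sum_{x\cdot y=0}\varphi(x/N,y/N)\,\mathrm e(\alpha x_1),\qquad\varphi\in C_c^\infty(\R^4).$$
We write $(x,y)=(se,s'e^\perp)$ and sum by parts in $s$. This gives
$$|\mathfrak m(\alpha)|\lesssim\frac1{\log N}\Big(1+\sum_{0<|e|\lesssim N}\frac1{|e|^2}\min\Big(1,\frac{|e|}{N\|\alpha e_1\|_{\R/\Z}}\Big)\Big).$$
Suppose that $|\mathfrak m(\alpha)|\geq\delta$ and that $N$ is large. Then, for some $L\in[N^{c\delta},N^{1-c\delta}]$, at least $c\delta L$ integers $n\in[1,L]$ satisfy $\|\alpha n\|_{\R/\Z}\lesssim_\delta L/N$.

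We use Vinogradov's lemma \cite[Lemma 3.2]{GT}: if $\alpha n$ lies in an arc of length $\varepsilon\leq\beta/2$ for at least $\beta L$ integers $n\in[1,L]$, where $0<\beta<1/2$, then $\|b\alpha\|_{\R/\Z}\lesssim_\beta\varepsilon/L$ for some integer $1\leq b\lesssim_\beta1$. Up to an error $O(\delta)$ in operator norm, we may therefore restrict $\mathfrak m$ to finitely many arcs $\alpha=\xi+\zeta/N$, with $\xi$ rational and $|\zeta|\lesssim_\delta1$.

The restricted operator depends on its argument only through the scalar products with the vectors $N^{-1/2}\mathrm e(\xi k)\,\mathrm e(\zeta k/N)\bar\chi'(k/N)$. These are generators of $\cS_2$, and they are continuous in $\zeta$, uniformly in $N$. Discretizing $\zeta$, we approximate our operator in norm by operators which involve finitely many such scalar products. This approximation persists when further variables are added, and (iv) follows.
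\end{proof}

\subsection{Positivity of the commutator}
Let $\cK=B^*B-BB^*$, $\cQ_S=C_SC_S^*$ and $\cQ=\sum_S\cQ_S$. We claim that, on $\bF_n$,
\begin{equation}\label{K}
\cK=\Gamma+\sum_{|U|=2}R_U-\cQ,\qquad R_U=\Pi_UR_U\Pi_U .
\end{equation}
Here $R$ is a bounded self-adjoint operator in two variables, which vanishes on antisymmetric functions.

Indeed, for $f\in\bF_n$, formula \eqref{B} gives $\|Bf\|^2=n\sum_{S'}(C_Sf,C_{S'}f)$. The term $S'=S$ gives $\Gamma$. By Lemma \ref{overlap}, the terms with $|S\cap S'|=4$ give the operators $R_U$, and those with $1\leq|S\cap S'|\leq3$ vanish. Each disjoint $S'$ gives $(JC_S^*f,C_S^*f)$, where $J$ exchanges $p$ with another variable. On the other hand,
$$\|B^*f\|^2=\binom n5\Big(\|C_S^*f\|^2+(n-5)(JC_S^*f,C_S^*f)\Big).$$
Since $n\binom{n-1}5=(n-5)\binom n5$, we obtain \eqref{K}. We also obtain
\begin{equation}\label{Bstar}
\|B^*f\|^2\leq n(\cQ f,f).
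\end{equation}

Let $\tilde M,\tilde P,\tilde W,\tilde Z$ be $M,P,W,Z$, centered and normalized in $L^2(\mu)$. They define orthonormal vectors, the first three in $\cS_2$ and the last one in $\cS_6$. Let $\mathbf I\subset\bF$ be the closed span of their symmetrized tensor products, including the constants.

\begin{proposition}\label{positive}
Set $\Pi_i^\perp=1-\sum_{U\ni i}\Pi_U$. On $\bF_n$ we have
\begin{equation}\label{pos}
\cK\geq\frac16\sum_i\gamma_i\Pi_i^\perp\geq0,\qquad\text{and}\quad\ker\cK\subset\mathbf I .
\end{equation}
\end{proposition}

\begin{proof}
The Cauchy--Schwarz inequality and Lemmas \ref{equi} and \ref{ineq} give $\cQ_S\leq\frac56\Gamma_S$. By \eqref{inter}, $\cQ_S$ commutes with $\Pi_U$ when $S\subset U$. Hence
$$\cQ_S\leq\tfrac56\Gamma_S\Pi_S^0+\sum_{U\supset S}\cQ_S\Pi_U .$$
Put $\cK_U=\Gamma_U+R_U$ if $|U|=2$, and $\cK_U=\sum_{j\in U}(\gamma_j-\cQ_{U\setminus\{j\}})$ if $|U|=6$. Lemma \ref{overlap} gives $\sum_{S\ni i}\Pi_S^0\leq\Pi_i^\perp$, and therefore
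\begin{equation}\label{split}
\cK\geq\sum_U\cK_U\Pi_U+\frac16\sum_i\gamma_i\Pi_i^\perp .
\end{equation}

We now show that $\cK_U\geq0$ on $\cS_{|U|}$ and determine its kernel. We may treat each $\xi$ separately. We shall use the following consequence of Lemma \ref{equi}. If a vector of $\cS_6^\xi$ with amplitude $\sum_i\mathrm e(\xi k_i)\varphi_i$ is zero, then, for every fixed integer resonance $(k_i^0)$,
\begin{equation}\label{vanish}
\sum_i\mathrm e(\xi k_i^0)\,\varphi_i=0\qquad d\kappa\,d\lambda\text{-almost everywhere.}
\end{equation}
We need only the zero resonance and the resonance between $(0,3,3)$ and $(1,1,4)$.

\emph{The case $|U|=2$.} On antisymmetric functions $\cK_U=\Gamma_U$ is injective. On symmetric functions $\cK_U=B^*B$. A symmetric element of $\cS_2^\xi$ has amplitude $\mathrm e(\xi k)(w\psi)(k/N)$, with $w\psi\in L^2(\R)$. Its image under $B$ has an amplitude proportional to
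$$\Big(\prod_{i=1}^6w(\kappa_i)\Big)^{1/2}\sum_{i=1}^6\iota_i\,\mathrm e(\xi k_i)\psi(\kappa_i),\qquad\kappa_i=k_i/N .$$
Suppose that this image vanishes and that $\psi\neq0$. The zero resonance gives $\sum\iota_i\psi(\kappa_i)=0$. This relation is translation invariant, so we may mollify $\psi$. Then $\psi(\kappa_1)+\psi(\kappa_3)+\psi(\kappa_5)$ is constant on each circle of the proof of Lemma \ref{ineq}. Thus any three points of the graph of $\psi'$ are collinear, and $\psi$ is a quadratic polynomial. Since $w\psi\in L^2$, it is affine.

We next use the second resonance, with all the $\kappa_i$ equal. With $\zeta=\mathrm e(\xi)$, it gives
$$0=1+2\zeta^3-2\zeta-\zeta^4=(1-\zeta)^3(1+\zeta).$$
If $\zeta=-1$, then $\psi$ is constant, because $\sum\iota_i\kappa_i=0$ is the only linear relation among the $\kappa_i$. The kernel is thus contained in the span of $\tilde M,\tilde P,\tilde W$.

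\emph{The case $|U|=6$.} Let $S=U\setminus\{j\}$. On neutral tuples we have $p=\bar q_j$, so $C_S^*C_S=\gamma_j$. Hence $\cQ_S\leq\gamma_j$, and $\cK_U\geq0$. If $\cK_Uf=0$, then $\gamma_jf=C_SC_S^*f$ for every $j$. So, for every $j$, the amplitude of $f$ can be written as
$$\Big(\prod_iw(\kappa_i)\Big)^{1/2}\mathrm e(\xi k_j)\,\psi_j(\kappa_j,\iota_j),\qquad\psi_j\in L^2_{\rm loc}.$$
The zero resonance gives $\psi_i(\kappa_i,\iota_i)=\psi_j(\kappa_j,\iota_j)$. Since $\kappa_i-\kappa_j$ takes all real values, mollification shows that all these functions are equal to one constant. If this constant is not zero, the second resonance forces $\xi=0$. Thus $f$ is a multiple of $\tilde Z$.

The inequality in \eqref{pos} now follows from \eqref{split}. If $\cK f=0$, then $\Pi_i^\perp f=0$ for all $i$, and $\cK_U\Pi_Uf=0$ for all $U$. The projections $\Pi_U$ commute. So $f$ is the sum of the vectors $\prod_U\Pi_Uf$ over the partitions of $\{1,\dots,n\}$ into sets $U$. Each of these vectors lies in the tensor product of the kernels found above. Hence $f\in\mathbf I$.
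\end{proof}

\subsection{A virial argument}
An invariant vector need not have finite mean degree, so Proposition \ref{positive} cannot be applied to it directly. We first restrict to a subspace on which $\cK$ controls $\Gamma$.

Let $\bF^{(d)}\subset\bF$ consist of the vectors supported on tuples which do not contain $d+1$ disjoint nonempty neutral subtuples. It contains $\bF_n$ for $n\leq d$. It is preserved by $B^*$, since merging a collision cannot increase the number of such subtuples.

It is also preserved by $B$. Indeed, an increase requires a neutral subtuple which contains some, but not all, of the five new particles. For a given initial tuple, this confines the collision to boundedly many affine hyperplanes. By Lemma \ref{equi} and compactness, such collisions have total weight $o(1)$, uniformly on $\{|k|\leq KN\}$. Since $C_S$ sends distinct tuples to functions with disjoint supports, their contribution is $o(1)$ in norm.

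From now on we work in $\bF^{(d)}$, and constants are independent of the degree $n$. Any product of $d+1$ distinct projections $\Pi_U$ vanishes on this space, so $\sum_U\Pi_U\leq d$ there. Put
$$\|f\|_\Gamma^2=\|f\|^2+(\Gamma f,f),\qquad A=B+B^* .$$
By \eqref{K} and \eqref{pos},
\begin{equation}\label{coercive}
\tfrac16\|f\|_\Gamma^2-O(\|f\|^2)\leq(\cK f,f)\lesssim\|f\|_\Gamma^2,\qquad(\cQ f,f)\lesssim\|f\|_\Gamma^2 .
\end{equation}

\begin{lemma}\label{second}
For finite vectors $f,g\in\bF^{(d)}$,
$$|([\cK,A]g,f)|+|([\Gamma,A]g,f)|\lesssim\|g\|_\Gamma\|f\|_\Gamma .$$
\end{lemma}

\begin{proof}
It suffices to consider $[\cK,B]$, with $g\in\bF_n$ and $f\in\bF_{n+4}$. The estimate for $\Gamma$ is contained in the same computation. Let $\cK^S$ be the sum of the terms in \eqref{K} which involve an index of $S$, and define $\cK^p$ likewise. The other terms commute with $C_S$, so
$$([\cK,B]g,f)=c_n(C_Sg,\Pi_S\cK^Sf)-c_n(\cK^pg,C_S^*f).$$
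By symmetry, $n\|C_Sg\|^2=(\Gamma g,g)$ and $\binom{n+4}5\|C_S^*f\|^2=(\cQ f,f)$.

Lemma \ref{overlap} gives $\sum_{S\ni i}\Pi_S\leq5$. The positive operator $\sum_{S\ni i}\cQ_S$ is therefore bounded uniformly in $n$, and
$$n\|\cK^pg\|^2\lesssim\Big(\Big(\Gamma+\sum_U\Pi_U+\cQ\Big)g,g\Big)\lesssim\|g\|_\Gamma^2 .$$
The same lemma gives
$$\Pi_S\cK^S=\Gamma_S\Pi_S-\cQ_S-\sum_{|S'\cap S|=4}\Pi_S\cQ_{S'}\Pi_{S\cup S'} .$$
In the last sum, terms with different sets $S\cup S'$ have orthogonal ranges. Summing over $S$, we get
$$\binom{n+4}5\|\Pi_S\cK^Sf\|^2\lesssim\sum_S\Big(\Big(\Gamma_S\Pi_S+\cQ_S+\sum_{U\supset S}\Pi_U\Big)f,f\Big)\lesssim\|f\|_\Gamma^2 .\qedhere$$
\end{proof}

\begin{proposition}\label{virial}
If $\psi\in\bF^{(d)}$ is orthogonal to $Dh$ for every finite vector $h\in\bF^{(d)}$, then $\psi\in\mathbf I$.
\end{proposition}

\begin{proof}
The assumption means that the components of $\psi$ satisfy
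\begin{equation}\label{rec}
B\psi_n=B^*\psi_{n+8}\qquad(n\in\Z),
\end{equation}
where $\psi_n=0$ for $n<0$. The main point is to show that $\|\psi\|_\Gamma<\infty$.

By \eqref{Bstar} and \eqref{coercive}, $B$ has norm $O(n)$ on vectors of degree $n$. Finite vectors are thus analytic for $A$, which is essentially self-adjoint by Nelson's theorem. Let $G=(A+is)^{-1}$, with $s$ large. For $\cN_r=\min(\cN,r)+1$, the operator $[\cN_r,A]\cN_r^{-1}$ is bounded uniformly in $r$. It follows that $G$ and $G^*$ preserve the domain of $\cN$. All the forms below are defined on this domain. Taking the imaginary part of $((A\pm is)f,(1+\Gamma)f)$ and using Lemma \ref{second}, we find
\begin{equation}\label{res}
\|Gf\|_\Gamma+\|G^*f\|_\Gamma\lesssim s^{-1}\|f\|_\Gamma .
\end{equation}

Let $\phi$ be a finite vector. Put $f=G\phi$, $Y=\frac12(G+G^*)$ and $h(s)=s(\cK f,f)$. Since $[A,D]=2\cK$, we have $[D,G]=2G\cK G$, and hence
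$$\Re(\cK f,G^*\phi)=-\Re(Y\phi,D\phi).$$
From $\partial_sf=-iGf$ and $G^*\phi=f+2isG^*f$ we obtain
$$h'(s)=\Re(\cK f,G^*\phi)-4s\Re(\cK f,iYf).$$
The last term has modulus $2s|([\cK,Y]f,f)|$. Since $[\cK,G]=G[A,\cK]G$, Lemma \ref{second} and \eqref{res} yield
$$h'(s)=-\Re(Y\phi,D\phi)+O\big(s^{-1}\|f\|_\Gamma^2\big).$$

We multiply by $1-(\Lambda/s)^{1/2}$ and integrate by parts on $[\Lambda,\infty)$. There is no boundary term, because $h(s)=O(1/s)$. By the spectral theorem, $\int_0^\infty|(Y\phi,D\phi)|\,ds\leq\frac\pi2\|\phi\|\|D\phi\|$. Therefore
$$\int_\Lambda^\infty\Big(\frac\Lambda s\Big)^{1/2}(\cK f,f)\,ds\lesssim\|\phi\|\|D\phi\|+\int_\Lambda^\infty\|f\|_\Gamma^2\,\frac{ds}s .$$
For large $\Lambda$, \eqref{coercive} allows us to absorb the last integral. Using $\|f\|\leq\|\phi\|/s$, we conclude that
\begin{equation}\label{apriori}
\int_\Lambda^{2\Lambda}\|G\phi\|_\Gamma^2\,ds\lesssim\|\phi\|\|D\phi\|+\|\phi\|^2/\Lambda .
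\end{equation}

Take $\phi=\chi(\cN/r)\psi$, where $\chi$ is a smooth cutoff equal to $1$ on $[0,1]$. By \eqref{rec}, $\|D\phi\|\lesssim\|\mathbf 1_{\cN\geq r/2}\psi\|$, which tends to zero as $r\to\infty$. By \eqref{apriori} and Fatou's lemma, there is $s\in[\Lambda,2\Lambda]$ such that $\|sG\psi\|_\Gamma\lesssim\|\psi\|$. Since $isG\psi\to\psi$ as $s\to\infty$, we obtain $\|\psi\|_\Gamma<\infty$.

Now \eqref{Bstar} and \eqref{coercive} give $\sum_{n\geq1}\|B^*\psi_n\|^2/n<\infty$. On the other hand, \eqref{rec} and $\cK\geq0$ give
$$\|B^*\psi_{n+8}\|=\|B\psi_n\|\geq\|B^*\psi_n\| .$$
As the harmonic series diverges, $B^*\psi_n=B\psi_n=0$ for all $n$. Thus $\cK\psi_n=0$, and $\psi_n\in\mathbf I$ by Proposition \ref{positive}.
\end{proof}

\subsection{End of the proof}\label{end}
We first identify $\mathbf I$. Multiply one of $\tilde M,\tilde P,\tilde W,\tilde Z$ by a Wick product of these variables, and expand by the product formula \cite{Ja}. A term in which a factor of the Wick product is only partly contracted is $o(1)$, by the splitting bounds in the proof of Lemma \ref{overlap}. A quadratic factor fully contracted with $\tilde Z$ gives zero, because the tuples in $Z$ are reduced. The remaining terms give the recurrence relation of the Hermite polynomials.

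The Hermite polynomials in $\tilde M,\tilde P,\tilde W,\tilde Z$ are therefore asymptotic to the corresponding Wick products, which form an orthogonal basis of $\mathbf I$. In particular, the sequence $\pi_dF$ represents the projection of $F$ onto $\mathbf I$.

It follows that $F-\pi_dF$ belongs to $\bF^{(d)}$ and is orthogonal to $\mathbf I$. By Proposition \ref{virial}, it lies within $\delta/2$ of $Dh$ for some finite vector $h$. Since $D$ is bounded in each degree, we may approximate $h$ by a bounded sequence in some $\cP_{d',K'}$. The inequality of Theorem \ref{th3} then holds on a set of indices which belongs to the ultrafilter, and hence along a subsequence. \qed

\section{Proof of Theorem \ref{th1}}\label{s4}
By Lemma \ref{count}(iii), the kernels of $\tilde M,\tilde P,\tilde W,\tilde Z$ have norm $o(1)$ when one variable is restricted to a set of $o(N)$ modes in $[-KN,KN]$. If $F$ depends only on such modes, Section \ref{end} shows that $\pi_dF=\int F\,d\mu+o(\|F\|)$. The first assertion of (i) thus follows from Theorem \ref{th2}. We apply it to $|g_k|^2$, uniformly for $|k|\leq KN$. The other modes contribute $O(m/K)$ to \eqref{equip}, and $K$ is arbitrary. This proves (i).

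In (ii), the measures $\sigma$ and $f\,d\rho$ differ by $o(1)$ in total variation, and $\Phi(s)_*(f\,d\rho)=f\circ\Phi(-s)\,d\rho$. Averages over $[-t,0]$ and over $[0,t]$ have the same law under $\rho$. We conclude by approximating $f$ in $L^1$ by a fixed polynomial and using (i). \qed

\medskip
We finally justify the remarks made after Theorem \ref{th2}.

\emph{Conservation of $P$.} Fix $\theta$ and $N$. Let $\psi(k)=k\chi(k/\Lambda)$, where $\chi$ is an even smooth cutoff equal to $1$ near the origin, and let $P_\Lambda=\sum\psi(k)|u_k|^2$. Then $P_\Lambda\to P$ in $L^2(\mu)$. The Wick kernels of $\cL P_\Lambda$ have degree $4$ or $6$ and contain the factor $\sum\psi(\iota_ik_i)$, where $\sum\iota_ik_i=0$. This factor vanishes unless the two largest frequencies are $\gtrsim\Lambda$, and it is bounded by a constant times the third largest. Hence $\|\cL P_\Lambda\|^2\lesssim_{\theta,N}\sum_{k\gtrsim\Lambda}k^{-3}\to0$, and $P$ is conserved by \eqref{chain}.

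For $F=\sum\varphi(k/N)|u_k|^2$, the correlation with $W$ tends to zero. Theorem \ref{th2}, applied to $F-\int F\,d\mu$ with $d=2$, then gives the description of $\langle F\rangle_\infty$ stated in the introduction.

\emph{Optimality.} Let $F$ have zero charge and energy, with $\|F\|_*\lesssim1$. Proposition \ref{nf}(i) and \eqref{chain} give
$$\|F\circ\Phi(t)-F\|_{L^2(\rho)}\lesssim\frac{|t|}T\big(\|DF\|+o(1)\big)+o(1).$$
With $F=|g_k|^2$ and $|k|\leq KN$, this shows that the actions are frozen for $t=o(T)$.

We have $DZ=0$, since $D$ is a multiple of the Hamiltonian vector field of $Z$. We also have $DW=0$. Indeed, reducing $\sum\iota_ik_i^2=0$ modulo $4$ shows that $\sum\iota_i\mathbf 1_{k_i\text{ odd}}$ is a multiple of $4$, and this sum lies in $[-3,3]$. By Lemma \ref{count}, $\|\tilde W\|_*$ and $\|\tilde Z\|_*$ are bounded. Hence $\tilde W$ and $\tilde Z$ are conserved up to $o(1)$ for $t=O(T)$.

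\end{document}
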